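\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sys}{sys}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bbh{\mathbb H}
\def\bbd{\mathbb D}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\SL{\mathrm{SL}}
\def\sa{\mathsf a}
\def\cusp{\mathsf c}
\def\spec{\mathsf s}

\begin{document}
\title[Rate of Benjamini-Schramm convergence]{The rate of Benjamini-Schramm convergence of Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a Teichm\"uller curve of area $v$ in $\cM_g$, the proportion of points with injectivity radius less than $r$ is $O_g(\sinh(r)\,v^{-1/(6g-6)}\log(2+v))$. The same bound holds for finite unions of Teichm\"uller curves, and for these the exponent is optimal. For a single curve the exponent cannot be improved beyond $1/(6g-7)$.
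\end{abstract}

\maketitle

\section{Quantitative Benjamini-Schramm convergence}

Let $\bbh$ be the hyperbolic plane of curvature $-1$. Let $V$ be a finite disjoint union of orbifolds $\Delta\backslash\bbh$, where each $\Delta\subset\mathrm{PSL}_2(\R)$ is a lattice, possibly with torsion. The injectivity radius at the image of $z\in\bbh$ is $\frac12\min_{e\ne h\in\Delta}d(z,hz)$, and $V_{<r}$ denotes the set where it is less than $r$. A sequence of such orbifolds \emph{Benjamini-Schramm converges} to $\bbh$ when $\area(V_{<r})/\area(V)\to0$ for every $r$. Our subject is the rate of this convergence.

Write $\cusp(V)$ for the number of cusps of $V$, and $\spec(V)$ for the total number of cusps and cone points. Let $p$ be a parabolic or elliptic fixed point of $\Delta$, with stabilizer $\Delta_p$. We denote by $B_p(A)\subset\bbh$ the horoball or ball centered at $p$ for which $\Delta_p\backslash B_p(A)$ has area $A$. The function
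\[
F_A(z)=\#\{p: z\in B_p(A)\}
\]
descends to $V$.

\begin{propos}\label{prop:criterion}
Let $A,\kappa>0$ and let $K\subset V$ be measurable. Suppose that:
\begin{enumerate}
\item for all but $s_0$ of the cusps and cone points $p$, the part of $\Delta_p\backslash B_p(A)$ lying over $K$ has area at least $\kappa A$;
\item $\int_KF_A(F_A-1)\le E$.
\end{enumerate}
Then
\begin{equation}\label{eq:special}
\spec(V)\le s_0+\frac{\area(V)+E}{\kappa A}.
\end{equation}
Moreover, for every $V$ and every $r>0$,
\begin{equation}\label{eq:thin}
\min(1,2\sinh r)\,\cusp(V)\le\area(V_{<r})\le\sinh(r)\Bigl(\pi\,\spec(V)+\sum_{\ell<2r}\frac{2\ell}{\sinh(\ell/2)}\Bigr),
\end{equation}
where $\ell$ runs over the translation lengths of the conjugacy classes of maximal cyclic hyperbolic subgroups.
\end{propos}

\begin{proof}
Unfolding and (1) give $\int_KF_A\ge\kappa A(\spec(V)-s_0)$. Since $F_A$ takes integer values, $F_A\le1+F_A(F_A-1)$. This proves \eqref{eq:special}.

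For \eqref{eq:thin} we take one maximal cyclic subgroup at a time, and measure modulo that subgroup the set of points moved less than $2r$. Let $d$ be the displacement of a point, and $\rho$ its distance to the fixed point or axis.

For $z\mapsto z+1$ we have $\sinh(d/2)=1/(2\operatorname{Im}z)$, so the area is $2\sinh r$. In an elliptic group of order $o$, every nontrivial element has $\sinh(d/2)\ge\sin(\pi/o)\sinh\rho\ge\frac2o\sinh\rho$. The cone of radius $\rho$ has area $\frac{2\pi}o(\cosh\rho-1)$, so the area in question is at most $\pi\sinh r$. For a hyperbolic element, $\sinh(d/2)=\sinh(\ell/2)\cosh\rho$. The tube of radius $\rho$ has area $2\ell\sinh\rho$, so the area is at most $2\ell\sinh(r)/\sinh(\ell/2)$, and it is zero if $\ell\ge2r$.

Summing gives the upper bound. The lower bound holds because the cusp neighborhoods of area $1$ are embedded and disjoint (Shimizu's lemma).
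\end{proof}

We apply Proposition~\ref{prop:criterion} to Teichm\"uller curves in \S\ref{sec:upper}, and construct curves with many cusps in \S\ref{sec:lower}. The main results are Theorems~\ref{thm:main} and~\ref{thm:sharp}.

\section{The space of quadratic differentials}\label{sec:upper}

Fix $g\ge2$, and put
\[
k=3g-3,\qquad n=6g-6.
\]
Let $\cT_g$ be Teichm\"uller space and $\cM_g=\Mod_g\backslash\cT_g$. Every nonzero holomorphic quadratic differential generates a Teichm\"uller disc $\bbd\subset\cT_g$. We identify $\bbd$ with $\bbh$, so that the Teichm\"uller distance $d_{\cT}$ is half the hyperbolic distance. The stabilizer of $\bbd$ in $\Mod_g$ acts on $\bbd$ through a Fuchsian group $\Delta$. When $\Delta$ is a lattice, $\Delta\backslash\bbh$ is a \emph{Teichm\"uller curve}. Two such curves are distinct if their discs lie in different $\Mod_g$-orbits. In this section all implied constants depend only on $g$.

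\begin{thm}\label{thm:main}
Let $V$ be the disjoint union of finitely many distinct Teichm\"uller curves in $\cM_g$, and let $v=\area(V)$. Then
\[
\spec(V)\ll v^{1-\frac1{6g-6}}\log(2+v),
\]
and for every $r>0$,
\[
\frac{\area(V_{<r})}{\area(V)}\ll\sinh(r)\,v^{-\frac1{6g-6}}\log(2+v).
\]
\end{thm}

\begin{cor}\label{cor:genus}
A Teichm\"uller curve of area $v$ in $\cM_g$ has genus
\[
\frac v{4\pi}+O\bigl(v^{1-\frac1{6g-6}}\log(2+v)\bigr).
\]
For $T\ge2$, the number of Teichm\"uller curves in $\cM_g$ of area at most $T$ is $O(T^{6g-7}(\log T)^{6g-6})$.
\end{cor}

\begin{proof}
The first claim follows from the theorem and Gauss--Bonnet. Every Teichm\"uller curve has a cusp \cite{V89}. So if there are $J$ curves of area at most $T$, then $J\ll(JT)^{1-1/n}\log(2+JT)$, which gives the second claim.
\end{proof}

Mohammadi and Rafi \cite[Thm.~3.1]{MR} proved Benjamini-Schramm convergence for distinct Teichm\"uller curves lifted to a fixed torsion free cover of $\cM_g$. Their proof uses the equidistribution theorem of \cite{EMM} and gives no rate. They also report a softer argument of Leininger and Wright, based on the lengths of closed geodesics. The injectivity radius can only grow in a cover, so the statements above contain their theorem. They add a rate, uniformly in $r$, and make the cover unnecessary.

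Smillie and Weiss \cite{SW} showed that only finitely many Veech surfaces in a stratum have bounded covolume, or a cusp of bounded area. The idea that two nearby cusps or cone points pin down the surface is taken from their paper. What we add is a count of such pairs with the right exponent.

Growth of the genus is known for the Weierstrass curves in genus two \cite{Muk} and for the Prym--Weierstrass curves; see Jeffreys and Matheus \cite{JM} and the references there. That paper treats further arithmetic families under conjectures on $\SL_2(\Z)$-orbits. Corollary~\ref{cor:genus} is unconditional and covers all Teichm\"uller curves.

\subsection*{Saddle connections and closed geodesics}
Each point $z$ of a disc carries a unit area differential, unique up to rotation. Let $\sys(z)$ be the length of its shortest saddle connection, and $\mathcal N(z,R)$ the number of its saddle connections of length at most $R$. Put
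\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_s=\begin{pmatrix}s^{1/2}&0\\0&s^{-1/2}\end{pmatrix}.
\]
If $q$ is the differential at $i\in\bbh$, then $hq$ lies over $h^{-1}i$. We use three known results.

\smallskip
(A) A Teichm\"uller geodesic lies in a unique disc. A mapping class which preserves a disc and acts on it hyperbolically is pseudo-Anosov, and its unique axis lies in that disc. The lengths of closed geodesics in $\cM_g$ are bounded below, and the number of length at most $R$ is $O(e^{nR}/R)$ \cite{EMi}.

\smallskip
(B) There is $\epsilon_0=\epsilon_0(g)>0$ with the following property \cite[Thm.~6.3]{MW}. Let $q$ have unit area and let $J$ be a compact interval. Suppose that each saddle connection has length at least $1$ on $u_tq$ for some $t\in J$. Then $\sys(u_tq)\ge\epsilon_0$ on at least half of $J$.

\smallskip
(C) For every Teichm\"uller curve $V$ and every $R>0$,
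\[
\int_V\mathcal N(z,R)\,dz\ll R^2\area(V).
\]
Indeed, by the Siegel--Veech formula \cite{V98,EMa}, the integral equals $c_VR^2\area(V)$, where $c_V$ is the quadratic growth rate of $\mathcal N$. This rate is bounded in terms of $g$ by \cite[Thm.~1.2 and the remark after it]{Doz}.

\smallskip
Two elementary facts will also be needed. Elliptic elements of $\Delta$ have order at most $84(g-1)$, by the Hurwitz bound. And if two elements of $\mathrm{PSL}_2(\R)$, each elliptic or parabolic, have different fixed points, then their commutator is hyperbolic.

From now on $V$ and $v$ are as in Theorem~\ref{thm:main}, and
\[
K=\{z\in V:\sys(z)\ge\epsilon_0\}.
\]

\subsection{Typical cusps and cones return to a compact set}

\begin{lemma}\label{lem:return}
For $A\ge8$, condition (1) of Proposition~\ref{prop:criterion} holds with $\kappa\gg1$ and $s_0\ll v/A$.
\end{lemma}

\begin{proof}
Let $p$ be a cusp, and rotate the differentials so that its direction is horizontal. The closed horocycle of length $a$ around $p$ is an orbit $\{u_tq\}$ of period $a$. On it, the length of each horizontal saddle connection is proportional to $\sqrt a$.

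Call $p$ exceptional if one of these lengths is less than $1$ when $a=A/2$. That saddle connection is then shorter than $1$ throughout $B_p(A/2)$. Different parabolic fixed points have different directions. So by unfolding and (C), the number of exceptional cusps is at most $\frac2A\int_V\mathcal N(z,1)\,dz\ll v/A$.

Suppose that $p$ is not exceptional and $A/2\le a\le A$. Only finitely many saddle connections of $q$ are shorter than $1$, and none of them is horizontal. Hence (B) applies to $J=[0,ja]$ for a large integer $j$, and half of the horocycle lies over $K$. Integrating in $a$ gives area at least $A/4$.

Now let $p$ be a cone point, and call it exceptional if $\sys(p)^2<8/A$. If $p\ne p'$ are elliptic fixed points, the commutator of the corresponding rotations is hyperbolic and moves $p$ by at most $4d(p,p')$. By (A), $d(p,p')\gg1$. So the cones of some fixed radius around the cone points are embedded and disjoint, and each has area $\gg1$. On an exceptional one, $\sys\ll A^{-1/2}$. By (C) there are $O(v/A)$ exceptional cone points.

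Suppose that $p=i$ is not exceptional and has order $o$, and let $q$ be the differential there. Consider $a_su_tq=u_{st}a_sq$ for $|t|\le1$ and $A/8\le s\le A/4$. A saddle connection of $q$ with holonomy $(x,y)$ has length at least $\sqrt s(|x|+|y|)\ge1$ for one of $t=\pm1$. By (B), for each $s$ at least half of these points lie over $K$.

The points in question are $z=-t+i/s$, and the area element is $dt\,ds$. They satisfy $\cosh d(i,z)-1\le s<oA/2\pi$, so they belong to $B_p(A)$. Hence the part of $\Delta_p\backslash B_p(A)$ over $K$ has area at least $A/(8o)$.
\end{proof}

\subsection{Counting multi-twists and torsion elements}
Fix $X_0\in\cT_g$. Write $\ell(\alpha)$ for hyperbolic length on $X_0$, $\Ext$ for extremal length, and $\tau_\alpha$ for the Dehn twist about $\alpha$. We have $1\ll\ell(\alpha)^2\ll\Ext_{X_0}(\alpha)$, and $\Ext_X\le e^{2d_{\cT}(X,Y)}\Ext_Y$ for all $X,Y$.

Let $\mathcal E(A)\subset\Mod_g$ consist of:
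\begin{itemize}
\item the multi-twists $\prod\tau_{\alpha_i}^{m_i}$ with $m_i\ge1$ and $m_i\Ext_{X_0}(\alpha_i)\le A$ for all $i$;
\item the elements which fix some $Y\in\cT_g$ with $e^{2d_{\cT}(X_0,Y)}\le A$.
\end{itemize}
The exponent in the next lemma is the one found by Han \cite{Han} and by Dowdall and Masur \cite{DM} for lattice point counts of twists and of torsion elements. We prove directly the form that we need.

\begin{lemma}\label{lem:count}
For $A\ge2$ we have $|\mathcal E(A)|\ll(A\log A)^{k}$.
\end{lemma}

\begin{proof}
We first claim that for $1\le j\le k$,
\begin{equation}\label{eq:sum}
\sum_{\alpha}\ \prod_{i=1}^j\frac A{\ell(\alpha_i)^2}\ll(A\log A)^k,
\end{equation}
where $\alpha$ runs over the $j$-tuples of distinct disjoint curves with $\ell(\alpha_i)^2\ll A$.

There are finitely many topological types of tuples, so we fix one. Mirzakhani's integration formula \cite{Mir1} states that for $f\ge0$,
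\[
\int_{\cM_g}\sum_\alpha f\bigl(\ell_X(\alpha_1),\dots,\ell_X(\alpha_j)\bigr)\,dX=\int_{\R_+^j}f(x)P(x)\,x_1\cdots x_j\,dx.
\]
Here the sum is over all tuples of that type, $dX$ is Weil--Petersson measure, and $P$ is a polynomial of degree $2k-2j$. Take $f=\prod(1+x_i)^{-2}$ on a cube $[0,C\sqrt A]^j$, and $f=0$ elsewhere. The right side is $O(A^{k-j}(\log A)^j)$. On a fixed neighborhood of $X_0$ all lengths are within a factor $2$ of their values at $X_0$, so \eqref{eq:sum} follows.

For a multi-twist in $\mathcal E(A)$ about a given $\alpha$, there are $O(A/\ell(\alpha_i)^2)$ choices of each $m_i$. So \eqref{eq:sum} bounds the number of multi-twists.

Now let $\phi$ fix $Y$, where $e^{2d_{\cT}(X_0,Y)}\le A$. Choose a short marking $\mu=(\alpha_i,\alpha_i^*)_{i\le k}$ of $Y$. That is, $\alpha$ is a pants decomposition chosen greedily by hyperbolic length, and $\alpha_i^*$ is shortest among the curves which miss the other $\alpha_j$ and cross $\alpha_i$ minimally. We use two standard properties \cite{Min,Raf}. First,
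\[
\Ext_Y(\alpha_i)\ll1\quad\text{and}\quad\Ext_Y(\alpha_i)\Ext_Y(\alpha_i^*)\ll1.
\]
Second, any two short markings of $Y$ have bounded intersection number.

The second property applies to $\mu$ and $\phi\mu$. Markings fill the surface and form finitely many $\Mod_g$-orbits, so $\mu$ determines $\phi$ up to $O(1)$ choices. The first property gives
\[
\ell(\alpha_i)^2\ll A\quad\text{and}\quad\ell(\alpha_i^*)\ll A/\ell(\alpha_i).
\]

Given $\alpha$, the candidates for $\alpha_i^*$ form at most two orbits of $\tau_{\alpha_i}$. For every curve $\eta$ we have \cite[Prop.~3.4]{FM}
\[
|s|\,i(\alpha_i,\alpha_i^*)\,i(\alpha_i,\eta)\le i(\tau_{\alpha_i}^s\alpha_i^*,\eta)+i(\alpha_i^*,\eta).
\]
Sum this over a fixed filling family of curves $\eta$, for which $\sum_\eta i(\cdot,\eta)\asymp\ell(\cdot)$. If both $\alpha_i^*$ and $\tau_{\alpha_i}^s\alpha_i^*$ satisfy the length bound, we get $|s|\ll A/\ell(\alpha_i)^2$. So there are $O(A/\ell(\alpha_i)^2)$ choices of $\alpha_i^*$, and \eqref{eq:sum} applies again.
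\end{proof}

\begin{lemma}\label{lem:pairs}
For $A\ge2$ we have $\int_KF_A(F_A-1)\ll(A\log A)^n$.
\end{lemma}

\begin{proof}
Over $K$ every essential curve has extremal length at least $\epsilon_0^2$. By Mumford's criterion there is a compact set $\mathcal K\subset\cT_g$, depending only on $g$, such that the sets $\bbd\cap\mathcal K$ cover $K$ as $\bbd$ runs over the discs lying over components of $V$. Each of these sets has bounded area. The components of $V$ are distinct, so a disc lies over only one of them. The integral is therefore bounded by a constant times the number of triples $(\bbd,p,p')$ with
\[
p\ne p'\quad\text{and}\quad B_p(A)\cap B_{p'}(A)\cap\mathcal K\ne\emptyset.
\]

Suppose that $X\in B_p(A)\cap\mathcal K$. We produce $\phi_p\in\mathcal E(CA)$ which preserves $\bbd$ and acts on it as a nontrivial element of $\Delta_p$.

If $p$ is elliptic, then $e^{2d_{\cT}(X,p)}=e^{d(X,p)}\ll A$, and any lift of a generator of $\Delta_p$ will do.

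If $p$ is parabolic, the surface decomposes into cylinders in the direction $p$ \cite{V89}, with core curves $\alpha_i$. Lift a generator of $\Delta_p$ to an affine map. Some power $\nu\ll1$ of this map fixes all separatrices in the direction $p$, and so it is a multi-twist $\phi_p=\prod\tau_{\alpha_i}^{m_i}$. After inverting it if necessary, all $m_i\ge1$. Let $a\le A$ be the length of the closed horocycle through $X$. The $i$-th cylinder on $X$ has modulus $m_i/(\nu a)$, so $m_i\Ext_X(\alpha_i)\le\nu A$. Since $d_{\cT}(X,X_0)\ll1$, we get $\phi_p\in\mathcal E(CA)$.

The commutator of $\phi_p$ and $\phi_{p'}$ acts hyperbolically on $\bbd$, so by (A) it determines $\bbd$. Hence the pair $(\phi_p,\phi_{p'})$ determines the triple. The number of triples is at most $|\mathcal E(CA)|^2$, and Lemma~\ref{lem:count} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Lemmas~\ref{lem:return} and~\ref{lem:pairs}, together with \eqref{eq:special}, give
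\[
\spec(V)\ll\frac{v+(A\log A)^n}A\qquad\text{for all }A\ge8.
\]
Note that $v\gg1$. The choice $A=\max\bigl(8,\,v^{1/n}/\log(2+v)\bigr)$ proves the first assertion.

By (A), different terms of the sum in \eqref{eq:thin} come from different closed geodesics of $\cM_g$. The Teichm\"uller length of such a geodesic is $\ell/2$. Therefore
\[
\sum_{\ell<2r}\frac{2\ell}{\sinh(\ell/2)}\ll\sum_{1\le R\le r+1}\frac{e^{nR}}R\cdot\frac R{e^R}\ll e^{(n-1)r}.
\]
If $r\le1$ or $e^r\le v^{1/n}$, this is $O(v^{1-1/n})$, and the second assertion follows from \eqref{eq:thin}. In the remaining case $\sinh(r)v^{-1/n}\gg1$, and there is nothing to prove.\qed

\section{Square-tiled surfaces}\label{sec:lower}

\begin{thm}\label{thm:sharp}
For every $g\ge2$ there is $\eta_g>0$ such that the following hold.
\begin{enumerate}
\item There are finite unions $V$ of distinct Teichm\"uller curves in $\cM_g$, of arbitrarily large area $v$, with $\cusp(V)\ge\eta_g\,v^{1-\frac1{6g-6}}$.
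\item There are infinitely many Teichm\"uller curves $V$ in $\cM_g$ whose area $v$ satisfies $\cusp(V)\ge\eta_g\,v^{1-\frac1{6g-7}}$.
\end{enumerate}
\end{thm}

By \eqref{eq:thin} and part (1), for each fixed $r$ both estimates of Theorem~\ref{thm:main} are optimal up to the logarithm. For single curves, fix $r$ and let $\vartheta_g$ be the supremum of the $\vartheta$ such that $\area(V_{<r})/v=O(v^{-\vartheta})$ for all Teichm\"uller curves in $\cM_g$. The two theorems give
\[
\frac1{6g-6}\le\vartheta_g\le\frac1{6g-7}.
\]
We expect the upper value to be the true one, but we have not proved this. Nor do we know whether the logarithm in Theorem~\ref{thm:main} is needed.

In this section a \emph{square-tiled surface} is a holomorphic quadratic differential of genus $g$ tiled by unit squares, with its zeros at vertices. Its \emph{holonomy lattice} is the subgroup of $\Z^2$ generated by the holonomy vectors of its saddle connections. The group $\SL_2(\Z)$ acts on square-tiled surfaces, and an orbit $\mathcal O$ generates a Teichm\"uller curve of area at most $\frac\pi3|\mathcal O|$. The number of surfaces with at most $T$ squares is $O(T^n)$, by the lattice point count underlying the Masur--Veech volumes; see \cite{DGZZ}.

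Theorem~\ref{thm:sharp} will follow from the existence of very large orbits.

\begin{propos}\label{prop:orbits}
There is $C=C(g)$ such that, for arbitrarily large $T$, there is a set of at least $T^n/C$ square-tiled surfaces with these properties:
\begin{enumerate}
\item each has at most $CT$ squares, a single horizontal cylinder, of height one, and a holonomy lattice of index at most $C$;
\item together they lie in at most $CT$ orbits of $\SL_2(\Z)$.
\end{enumerate}
\end{propos}

In particular, for infinitely many $N$ some orbit contains $\gg N^{6g-7}$ surfaces with $N$ squares. This is the order of growth conjectured for generic orbits in the parallel setting of Abelian strata \cite[Conj.~1.10]{JM}. We obtain it only for some orbits. The use of coprime circumferences to twist cylinders independently goes back to the classification in $\mathcal H(2)$ by Hubert and Leli\`evre \cite{HL} and McMullen \cite{McM}.

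\subsection*{Dehn--Thurston coordinates}
Let $\beta=\beta_1+\dots+\beta_k$ be a pants decomposition. For a measured lamination $\xi$ put $c(\xi)=(i(\xi,\beta_j))_j$. For $c\in\R^k$ put $\sa(c)=\sum c_j$, so that $\sa(c(\xi))=i(\xi,\beta)$.

The laminations which meet every $\beta_j$ have coordinates $(c,t)\in\Omega=\R_{>0}^k\times\R^k$; see \cite{PH,Pen}. The integral multicurves are the points of a lattice $\Lambda\subset\Z^{2k}$, defined by parity conditions on $c$. The coordinates are additive under disjoint union, and Thurston measure is a multiple of Lebesgue measure. Each mapping class acts continuously, and is linear on each of finitely many polyhedral cones.

Let $\xi\in\Lambda\cap\Omega$, and let $b_1,\dots,b_k$ be positive integers. The multicurves $\xi$ and $\sum b_j\beta_j$ fill the surface. Placing a unit square at each intersection point gives a square-tiled surface $q(\xi,\sum b_j\beta_j)$. Its vertical cylinders have circumferences $c_j$ and widths $b_j$. Its horizontal cylinders correspond to the components of $\xi$, and their heights are the weights of these components.

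The twist $\tau_{\beta_j}$ changes $t_j$ by $\pm c_j$, and the unit vertical shear changes $t$ by $\pm b$. So for fixed $b$ and $c$, the $\SL_2(\Z)$-orbit of the surface depends only on the class of $t$ in
\begin{equation}\label{eq:torus}
\Bigl(\prod_j\Z/c_j\Z\Bigr)\Big/\langle b\rangle.
\end{equation}

\subsection{A pair of pants decompositions}
We will use the usual slope coordinates on a four-holed sphere. Its non-peripheral integral multicurves are $\delta(x,y)$ with $(x,y)\in\Z^2/\pm$, and $\delta(x,y)$ consists of $\gcd(x,y)$ copies of one curve. An essential arc $\sigma$ has a primitive slope $(x_\sigma,y_\sigma)$, and
\begin{equation}\label{eq:arc}
i(\sigma,\delta(x,y))=\varepsilon_\sigma|y_\sigma x-x_\sigma y|.
\end{equation}
Here $\varepsilon_\sigma=1$ if $\sigma$ joins different boundary components, and $\varepsilon_\sigma=2$ otherwise.

\begin{lemma}\label{lem:config}
There are pants decompositions $\gamma$ and $\beta$ for which the vectors $w_l=c(\gamma_l)$ have the following properties.
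\begin{enumerate}
\item They form a basis of $\R^k$, and all coordinates of $w_k$ are positive.
\item For $l<k$, the component $Y_l$ of the complement of $\bigcup_{j\ne l}\gamma_j$ which contains $\gamma_l$ is a four-holed sphere. There are slope coordinates $\delta_l$ on $Y_l$ with $\delta_l(1,0)=\gamma_l$, a vector $w_l'\in\Z^k$, and $\epsilon>0$, such that
\[
c(\delta_l(x,y))=xw_l+yw_l'\qquad\text{for }0\le y\le\epsilon x.
\]
\item The vectors $e_l=\sa(w_l)w_l'-\sa(w_l')w_l$, $l<k$, are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\gamma$ so that every pair of pants has three distinct cuffs. Then each $Y_l$ is a four-holed sphere. Number the curves so that each $\gamma_l$ with $l<k$ shares a pair of pants with a curve of larger index. For instance, order them by decreasing distance from $\gamma_k$ in the dual graph.

For $j=k,k-1,\dots,1$ in turn, replace $\gamma_j$ in the pants decomposition $\{\gamma_1,\dots,\gamma_j,\beta_{j+1},\dots,\beta_k\}$ by a different curve $\beta_j$, so as to obtain a new pants decomposition. Then $\beta_j$ crosses $\gamma_j$ and misses $\gamma_l$ for $l<j$. The intersection matrix is triangular, so the $w_l$ form a basis.

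Take all curves to be geodesics. Let $P$ be a pair of pants of $\gamma$, and let $\gamma_u$ be its \emph{top cuff}, the cuff of largest index. The curve $\beta_u$ crosses $\gamma_u$ and misses the other two cuffs. So it contains an arc in $P$ from $\gamma_u$ to itself. An essential arc in $P$ with no endpoint on $\gamma_u$ would cross this arc. Hence
\begin{equation}\label{eq:top}
\text{every arc of $\beta\cap P$ has an endpoint on the top cuff of $P$.}
\end{equation}
Thus a component of $\beta$ which crosses $\gamma_l$, $l<k$, also crosses a curve of larger index. So every $\beta_j$ crosses $\gamma_k$. This proves (1), and shows that $\beta\cap Y_l$ consists of arcs for $l<k$.

Fix $l<k$, and slope coordinates on $Y_l$ with $\delta_l(1,0)=\gamma_l$. Summing \eqref{eq:arc} over the arcs of each $\beta_j\cap Y_l$ gives, for small $\epsilon$,
\[
c(\delta_l(x,y))=xw_l+yp_l+|y|f_l\qquad\text{for }|y|\le\epsilon x.
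\]
Here $p_l\in\Z^k$, and the $j$-th coordinate of $f_l$ is the sum of $\varepsilon_\sigma$ over the arcs of $\beta_j\cap Y_l$ which miss $\gamma_l$.

Let $P$ be one of the two pairs of pants in $Y_l$, with top cuff $\gamma_u$. If $u=l$, then by \eqref{eq:top} it contains no such arc. Suppose that $u>l$. For an arc in $P$ missing $\gamma_l$, the number $\varepsilon_\sigma$ is its number of endpoints on $\gamma_u$. Every other arc of $\beta\cap P$ runs from $\gamma_u$ to $\gamma_l$. In both cases, therefore, $P$ contributes $w_u-w_l$ to $f_l$. So
\[
f_l=w_u+w_{u'}-2w_l,
\]
where $u,u'\ge l$, and at least one of them exceeds $l$. Let $f_l'$ be the sum of those of $w_u,w_{u'}$ whose index exceeds $l$.

Replacing $y$ by $-y$ if we wish, we obtain (2) with either choice $w_l'=\pm p_l+f_l$. The two resulting vectors $e_l^\pm$ satisfy
\[
e_l^++e_l^-=2\bigl(\sa(w_l)f_l'-\sa(f_l')w_l\bigr).
\]
This vector lies in the span of $w_l,\dots,w_k$ and has a nonzero $w_l$-coefficient. So these $k-1$ sums are linearly independent. Expanding their wedge product, we find a choice of signs for which (3) holds.
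\end{proof}

We fix these data for the rest of the paper. Let $z_*=(w_k,t_*)\in\Lambda\cap\Omega$ be the coordinates of $\gamma_k$. Let $\mathcal W=\sum\R_{>0}w_j$, an open cone in $\R^k_{>0}$, and let $D$ be the index of $\sum\Z w_j$ in $\Z^k$.

\subsection{Typical surfaces in a congruence class lie in few orbits}
Let $M\ge1$ be an integer, and put $Q=DM$. Call $c\in\Z_{>0}^k$ \emph{good} if
\[
c\equiv w_k\pmod Q\qquad\text{and}\qquad\gcd(c_i,c_j)\mid M\ \text{ for all }i\ne j.
\]
Suppose that $c$ is good. Apply the Chinese remainder theorem to \eqref{eq:torus} with $b=(1,\dots,1)$. It shows that the surfaces $q(\xi,\beta)$, where $\xi=(c,t)$ and $t\equiv t_*\pmod M$, all lie in one $\SL_2(\Z)$-orbit. We denote this orbit by $\mathcal O(c)$.

\begin{lemma}\label{lem:few}
Let $\mathcal B\subset\mathcal W$ be compact and let $\eta>0$. For all large $T$ there is a collection of $O_{M,\mathcal B,\eta}(T)$ orbits which includes $\mathcal O(c)$ for all but $\eta T^k$ of the good $c\in T\mathcal B$.
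\end{lemma}

\begin{proof}
Implied constants in this proof may depend on $M$ and $\mathcal B$. Put $d=k-1\ge2$ and $R=\lfloor\theta T\rfloor$, where $\theta=\theta(M,\mathcal B)>0$ is small. Consider the \emph{boxes}
\[
\Bigl\{c_0+Q\sum_{l\le d}s_le_l:\ s_l\in\{1,\dots,R\}\Bigr\},\qquad c_0\equiv w_k\pmod Q,
\]
which meet $T\mathcal B$. There are $O(T^k)$ of them, and each good $c\in T\mathcal B$ lies in exactly $R^d$ of them.

\emph{Orbits along a line.} Fix $l\le d$, and a line $\{c^0+Qse_l:1\le s\le R\}$ of a box, so that $s=s_l$. Write $c^0=\sum h_jw_j$. Since $c^0-w_k\in DM\Z^k$, the $h_j$ are integers and $h\equiv(0,\dots,0,1)\pmod M$. If $\theta$ is small enough, then $h_j\asymp T$ for all $j$, and Lemma~\ref{lem:config}(2) applies to the last term of
\[
\xi_s=\sum_{j\ne l}h_j\gamma_j+\delta_l\bigl(h_l-Qs\,\sa(w_l'),\ Qs\,\sa(w_l)\bigr).
\]
It gives $c(\xi_s)=c^0+Qse_l$. Moreover $\xi_s$ is the disjoint union of $\gamma_k$ and $M$ copies of an integral multicurve, so its twist coordinates are congruent to $t_*$ modulo $M$. Therefore
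\[
q(\xi_s,\beta)\in\mathcal O(c^0+Qse_l)\qquad\text{whenever $c^0+Qse_l$ is good.}
\]

We now exchange the two directions, noting that $\xi_s$ is itself a weighted pants decomposition. Its last term is $m\delta$ for a curve $\delta\subset Y_l$ and an integer $m\ge1$. Since $\sa(e_l)=0$,
\[
i(\beta,\gamma_j)=\sa(w_j),\qquad m\,i(\beta,\delta)=h_l\,\sa(w_l).
\]
Neither right side depends on $s$.

Up to a homeomorphism supported in $Y_l$, there are three possibilities for $\delta$. Fix one of them and fix $m$. Then the weighted pants decomposition $\xi_s$ and its intersection numbers with $\beta$ are fixed, so we may apply \eqref{eq:torus} with the roles of $\xi_s$ and $\beta$ reversed. The vector of weights has order at least $i(\beta,\delta)/m$, so the group \eqref{eq:torus} has order at most $m\prod_{j\ne l}\sa(w_j)$. Thus the surfaces $q(\xi_s,\beta)$ with a given $m$ lie in $O(m)$ orbits.

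The integer $m$ divides both $Qs\,\sa(w_l)$ and $h_l\,\sa(w_l)$, so $m\ll\gcd(h_l,s)$. Let $G\ge1$. We conclude that on the good points of the line with $\gcd(h_l,s)\le G$, the function $\mathcal O(\cdot)$ takes $O(G^2)$ values.

\emph{From lines to boxes.} Discard a point from a box if $\gcd(h_l,s_l)>G$ for some $l$, where $h$ belongs to the line through that point in direction $e_l$. For a fixed $l$, a pair consisting of a box and one of its points is determined by $h$ and $s_1,\dots,s_d$. So the number of discarded pairs is
\[
\ll T^{k-1}R^{d-1}\sum_{u>G}\frac Tu\cdot\frac Ru\ll\frac{T^kR^d}G.
\]

In one box, partition the remaining good points into the level sets $E$ of $\mathcal O(\cdot)$. Let $\pi_l$ be the projection along $e_l$. The Loomis--Whitney inequality \cite{LW} states that $|E|^{d-1}\le\prod_l|\pi_lE|$. Combined with the bound on each line, it gives
\begin{equation}\label{eq:LW}
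\sum_E|E|^{1-1/d}\le\sum_l\sum_E|\pi_lE|\ll G^2R^{d-1}.
\end{equation}

Let $\lambda>0$. Call an orbit \emph{popular} if it equals $\mathcal O(c)$ for at least $\lambda R^d$ good points $c$ in the union of the boxes. This union has $O(T^k)$ points, so there are $O(T/\lambda)$ popular orbits. A level set $E$ of an unpopular orbit has $|E|^{1/d}\le\lambda^{1/d}R$. By \eqref{eq:LW}, such level sets contain $O(\lambda^{1/d}G^2R^d)$ points of each box.

Sum over the boxes and divide by $R^d$. The number of good $c\in T\mathcal B$ with $\mathcal O(c)$ unpopular is then
\[
\ll T^k\bigl(G^{-1}+\lambda^{1/d}G^2\bigr).
\]
It remains to take $G$ large and then $\lambda$ small.
\end{proof}

\subsection{Simple curves in a congruence class}
Let $\mathcal S\subset\Lambda\cap\Omega$ be the set of points which represent curves in the orbit $\Mod_g\cdot\gamma_k$. By a \emph{cell} we mean a nonempty bounded open convex set whose closure lies in $\Omega$. Mirzakhani \cite[Thm.~6.4]{Mir2} proved that the rescaled counting measures on $\Mod_g\cdot\gamma_k$ converge to a positive multiple of Thurston measure. So there is $\rho>0$ such that for every cell $B$,
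\begin{equation}\label{eq:mirz}
\frac{|\mathcal S\cap TB|}{|\Lambda\cap TB|}\to\rho\qquad\text{as }T\to\infty.
\end{equation}
Call a class $\mathfrak c\in\Lambda/Q\Lambda$ \emph{rich in $B$} if
\[
\limsup_{T\to\infty}\frac{|\mathcal S\cap\mathfrak c\cap TB|}{|\mathfrak c\cap TB|}\ge\rho.
\]

\begin{lemma}\label{lem:rich}
For every $Q\ge1$, the class $z_*+Q\Lambda$ is rich in some cell whose closure lies in $\mathcal W\times\R^k$.
\end{lemma}

\begin{proof}
For a nonempty open cone $U\subset\Omega$, let $\mathcal D(U)$ be the set of classes which are rich in some cell with closure in $U$. By \eqref{eq:mirz} this set is nonempty. Choose $U$ with $|\mathcal D(U)|$ minimal. Then $\mathcal D(U')=\mathcal D(U)$ for every nonempty open cone $U'\subset U$.

Pick $\mathfrak c\in\mathcal D(U)$, a point $z_0\in\mathcal S\cap\mathfrak c\cap U$, and a mapping class $\phi$ with $\phi z_*=z_0$. The map $\phi$ is continuous and piecewise linear, and $z_*$ lies in the closure of $\mathcal W\times\R^k$. So there is an open cone $U_1\subset\mathcal W\times\R^k$, with $z_*$ in its closure, such that $\phi U_1\subset U$ and $\phi$ agrees on $U_1$ with a linear isomorphism $\Phi$.

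By continuity $\Phi z_*=z_0$. The map $\Phi$ takes $\Lambda\cap U_1$ onto $\Lambda\cap\phi U_1$. Both sets generate $\Lambda$, so $\Phi$ is an automorphism of $\Lambda$, and it takes $z_*+Q\Lambda$ onto $\mathfrak c$. It also takes $\mathcal S\cap U_1$ onto $\mathcal S\cap\phi U_1$.

Since $\mathfrak c\in\mathcal D(\phi U_1)$, it is rich in a cell $B'$ with closure in $\phi U_1$. The cell $\Phi^{-1}B'$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orbits}]
Choose an integer $L$ larger than $2$, $D$, $2k^2/\rho$ and all coordinates of $w_k$. Put $M=(L!)^2$ and $Q=DM$. Let $\mathfrak c=z_*+Q\Lambda$, and let $B$ be the cell given by Lemma~\ref{lem:rich}.

Let $(c,t)\in\mathfrak c\cap\Omega$. At a prime $p\le L$, each $c_j$ has the same valuation as the $j$-th coordinate of $w_k$, and this is less than the valuation of $M$. So $c$ is good unless some prime $p>L$ divides two of its coordinates.

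A prime $p>L$ does not divide $2Q$. So the points of $\mathfrak c\cap TB$ at which it divides two given coordinates have limiting proportion $p^{-2}$. Their number is also $O_B(T^n/p^2)$ uniformly in $p$ and $T$, because the $c_j$ are positive and $O_B(T)$. Hence the points of $\mathfrak c\cap TB$ with $c$ not good have upper limiting proportion at most
\[
k^2\sum_{p>L}p^{-2}\le k^2/L<\rho/2.
\]
Since $\mathfrak c$ is rich in $B$, for arbitrarily large $T$ there are $\gg T^n$ curves $\xi=(c,t)\in\mathcal S\cap\mathfrak c\cap TB$ with $c$ good. For each of them, $q(\xi,\beta)\in\mathcal O(c)$.

Let $\mathcal B\subset\mathcal W$ be the projection of $\overline B$. Each $c$ is the projection of $O(T^k)$ points of $\Lambda\cap TB$. So Lemma~\ref{lem:few}, with $\eta$ small, shows that for at least half of our curves the surfaces $q(\xi,\beta)$ lie in $O(T)$ orbits.

Two curves give the same surface only if they differ by a mapping class preserving $\beta$. The twists about the $\beta_j$ generate a subgroup of finite index in the stabilizer of $\beta$. Each orbit of this subgroup has $O(1)$ points in $TB$, since there $c_j\gg T$ and $|t_j|\ll T$. We therefore obtain $\gg T^n$ different surfaces.

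Each of them has $\sa(c)\ll T$ squares. Since $\xi$ is a single curve, it has one horizontal cylinder, of height one. Its holonomy lattice contains all the vectors $(0,c_j)$, and hence $(0,M)$. It also contains a vector $(1,y)$, coming from a saddle connection across a vertical cylinder. So its index is at most $M$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}
Take $T$ and the surfaces of Proposition~\ref{prop:orbits}. They generate $O(T)$ distinct Teichm\"uller curves $V_1,V_2,\dots$. There are $O(T^n)$ surfaces with at most $CT$ squares, so
\[
\sum_j\area(V_j)\ll T^n.
\]

The horizontal direction of each surface determines a cusp of one of the $V_j$. Suppose that $q$ and $q'$ determine the same cusp. Both cylinders have height one, so $q'=\bigl(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\bigr)q$ with $a>0$. This matrix takes the holonomy lattice of $q$ onto that of $q'$. Hence $a$ is the ratio of their indices, and has $O(1)$ possible values.

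For fixed $q$ and $a$, the possible $q'$ differ by horizontal shears. These shears are integral, since a saddle connection across the cylinder has integral holonomy $(x,1)$. They matter only modulo the circumference, which is at most $CT$. So each cusp arises from $O(T)$ surfaces, and
\[
\sum_j\cusp(V_j)\gg T^{n-1}.
\]
The union of the $V_j$ proves (1). Its area tends to infinity with $T$, because by \eqref{eq:thin} the area is at least the number of cusps.

For (2), let $\eta>0$ be small. The curves with $\cusp(V_j)<\eta T^{n-2}$ have $O(\eta T^{n-1})$ cusps in total. So do the curves with $\cusp(V_j)<\eta\area(V_j)/T$. Hence some curve $V=V_j$ is of neither kind, and it satisfies
\[
\cusp(V)^{n-1}\ge\eta T^{n-2}\Bigl(\frac{\eta\area(V)}T\Bigr)^{n-2}=\eta^{n-1}\area(V)^{n-2}.
\]
This is the inequality in (2). Since $\cusp(V)\ge\eta T^{n-2}$ and $T$ is arbitrarily large, there are infinitely many such curves.\qed

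\end{document}
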